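\documentclass[12pt]{article}

\usepackage{amsfonts, amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{condition}{Condition}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\lp}[2]{\langle #1,#2\rangle}

\title{Accumulation points of sphere packings\\ of the cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider packings of round balls in the three-dimensional sphere
in which the balls are indexed by $\Z^3$ and neighbors touch. We
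prove that every such packing has exactly one accumulation point.
This solves a problem of Benjamini and Schramm. When the point is
sent to infinity, neighboring radii are comparable and the centers
depend quasisymmetrically on the index, with absolute constants. The
accumulation point is also unique for contact graphs that are
quasi-isometric to $\Z^3$ and whose cycles are uniformly generated by
triangles and quadrilaterals.
\end{abstract}

\setcounter{tocdepth}{2} \tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{\protect\numberline{}Introduction}

Packings with a prescribed pattern of tangencies go back to
Koebe~\cite{Koebe}, who realized every finite planar graph as the
contact graph of a family of discs. They have since become a tool in
conformal mapping, hyperbolic geometry, and the theory of random
walks.

In the plane, infinite packings are well understood. Rodin and
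Sullivan~\cite{RS} showed that neighboring discs in a triangulated
packing of bounded degree have comparable radii (the ring lemma), and
they used quasiconformal maps to prove that the hexagonal packing is
rigid. He and Schramm~\cite{HS} proved that a bounded degree
triangulation of the plane is the contact graph of a locally finite
packing of the plane exactly when it is recurrent.

Much less is known in space. Kuperberg and Schramm~\cite{KS} bounded
the average degree of a contact graph, and Cooper and Rivin~\cite{CR}
studied the local rigidity of packings modeled on triangulations.
Benjamini and Schramm~\cite{BS} brought nonlinear potential theory to
the subject and proved, among other things, that $\Z^4$ cannot be
packed in $\R^3$. Their approach was developed by Benjamini and
Curien~\cite{BC} and by Pansu~\cite{Pansu}.

The lattice $\Z^3$ is the borderline case for this approach. Let
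$B_v$, $v\in\Z^3$, be closed round balls in $S^3=\R^3\cup\{\infty\}$
with disjoint interiors, and suppose that
$$
 B_u\cap B_v\ne\varnothing\quad\text{whenever } |u-v|=1.
$$
Problem~2 in~\cite{BS} asks for a proof that the centers of these
balls have only one accumulation point. As far as we know, it has
remained open.

The difficulty is the following. The total volume of the balls is
finite, so the map taking $v$ to the center of $B_v$ has gradient in
$\ell^3$. In dimension three this is the critical Sobolev exponent,
and a function such as $\sin\ln\ln|x|$ has finite energy near infinity
but no limit. Such a slow drift does occur if neighbors are only
required to be at a distance comparable with their radii: the balls
may then accumulate on a whole circle. Rigidity does not help either,
since the packings in question depend on infinitely many parameters.
Both facts are shown in Sec.~\ref{sectEx}.

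\smallskip

In this paper we solve the problem (Theorem~\ref{thMain}). We also
extend the result to a class of graphs containing the edge graphs of
all periodic tilings of $\R^3$ with triangular and quadrilateral faces
(Theorem~\ref{thGraphs}). For $\Z^3$ we go on to describe the packing
near its accumulation point. Once that point is placed at infinity, a
ring lemma holds, the centers form a quasisymmetric image of $\Z^3$,
and the balls enlarged by an absolute factor cover $\R^3$
(Theorem~\ref{thQS}).

One step of the proof, the comparison of scales, draws on an analogy
with the work of Gurevich~\cite{Gur} on
nonlocal elliptic problems in plane angles. There, too, the decisive
functions lie in a critical Sobolev space and have no value at the
singular point. Gurevich overcomes this with two observations.
(I)~The difference $u(y)-u(\mathcal G_0y)$, where $\mathcal G_0$ is a
rotation followed by a dilation, satisfies the Hardy inequality that
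fails for $u$ itself \cite[Lemma~2.2]{Gur}. (II)~Suppose that, at the
critical rate of growth, the dilation invariant model problem has only
polynomial solutions, and none with a factor $\ln r$. (The
corresponding eigenvalue is then called proper, after
Kondrat'ev~\cite{Kon}.) Then quantities that annihilate these
polynomials can be estimated as if there were no critical solutions at
all \cite[Definition~3.1 and Lemma~3.4]{Gur}.

We obtain nonlinear analogues of these observations, without using any
theorem of~\cite{Gur}. The solutions of our model problem are the
scaling limits of packings. We prove that they are constants or
quasiconformal homeomorphisms of $S^3$, which excludes logarithmic
solutions. It follows that the differences between consecutive scales,
which annihilate the constants and are a priori only cube summable,
decay geometrically.

Three further ideas are borrowed. Maehara and Oshiro~\cite{MO} found
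that two cycles of four balls can be linked only if each ball of one
touches each ball of the other. We give a proof of this fact in the
form that we need. Linking numbers were used to fix the sign of a
Jacobian by Hencl and Mal\'y~\cite{HM} and, for weak limits, by Hencl
and Onninen~\cite{HO}. Deriving decay from a comparison of three
consecutive scales is a familiar device in geometric analysis; see
Simon~\cite{Simon}.

\smallskip

Section~\ref{sectStatement} contains the definitions and the results
that we quote. In Sec.~\ref{sectLink} we compute linking numbers of
cycles of balls, and in Sec.~\ref{sectModel} we use them to solve the
model problem. The uniqueness of the accumulation point is proved in
Sec.~\ref{sectMain}, and the behavior of the packing near that point
is studied in Sec.~\ref{sectQS}. Section~\ref{sectEx} contains three
examples. The last one shows that the ball of radius $4$ in $\Z^4$ is
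not a contact graph in $S^3$, which gives an explicit bound in
Problem~3 of~\cite{BS} for round balls in dimension three.

The argument is specific to dimension three, and we make no claim
about packings of $\Z^d$ in $S^d$ for $d\ge4$. The constants in
Theorem~\ref{thQS} come from compactness and are not explicit.

\section{Statement of the Problem}\label{sectStatement}

\subsection{Packings and linking numbers}

We identify the unit sphere $S^3\subset\R^4$ with $\R^3\cup\{\infty\}$
by stereographic projection. The chordal metric on $S^3$ is denoted by
$d$, and $\diam$ always refers to it. We write $|\cdot|$ for the
Euclidean norm, the operator norm, and Lebesgue measure. In the space
$\R^3\supset\Z^3$ of indices we also use the maximum norm $\|\cdot\|$,
and distances between sets of indices are measured in this norm. Put
$$
 Q(a,\rho)=\{x\in\R^3:\|x-a\|\le\rho\},\qquad Q=Q(0,1).
$$
All M\"obius transformations are assumed to preserve orientation.

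A {\em ball} is a closed spherical cap of angular radius in $(0,\pi)$.
A {\em packing} is a family of at least three balls with pairwise
disjoint interiors. Two balls of a packing have at most one common
point, and no point lies in three balls. The {\em contact graph}
$\Gamma$ has the balls as vertices and the pairs of touching balls as
edges. Comparing volumes gives
\begin{equation}\label{eqVolume}
 \sum_B(\diam B)^3\le C
\end{equation}
with an absolute constant. An {\em accumulation point} is a point each
of whose neighborhoods meets infinitely many balls.
By~\eqref{eqVolume}, this is the same as an accumulation point of the
centers.

\begin{definition}
A {\em $\Z^3$-packing} is a packing $(B_v)_{v\in\Z^3}$ in which $B_u$
touches $B_v$ whenever $|u-v|=1$. Other tangencies are allowed.
\end{definition}

We {\em mark} a packing by choosing an interior point in each ball. An
edge $BB'$ of $\Gamma$ is then realized by a path between the two
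marks which passes through the point of contact and otherwise stays in
the interiors of $B$ and $B'$. In this way an integer $1$-cycle of
$\Gamma$ becomes a singular cycle in $S^3$. Cycles $c$, $c'$ with no
common vertex have disjoint realizations, so their linking number
$\lk(c,c')$ is defined. It is additive in each argument and invariant
under M\"obius transformations. It does not depend on the choices
made, because an open Euclidean ball together with any set of its
boundary points is convex.

We use the standard properties of linking numbers
\cite[Ch.~5, Sec.~D]{Rolfsen}. In particular, they are stable under
uniformly small perturbations of disjoint curves. They vanish for
cycles that bound disjoint singular $2$-chains in the closed unit ball
of $\R^4$.

\subsection{Lattices of balls}

It is convenient to treat $\Z^3$ and more general graphs together.
Consider a marked packing. Let $\iota$ assign to each $v\in\Z^3$ a
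vertex $\iota(v)$ of $\Gamma$, and to each edge $uv$ of $\Z^3$ a walk
in $\Gamma$ from $\iota(u)$ to $\iota(v)$, which is reversed when the
edge is reversed. Then $\iota$ takes cycles of $\Z^3$ to cycles of
$\Gamma$. A {\em unit square} is a cycle of length four in $\Z^3$. Fix
an integer $M\ge1$.

\begin{condition}\label{condWalk}
Each walk has at most $M$ edges. If the walks assigned to two edges of
$\Z^3$ visit a common ball, then these edges are at distance at most
$M$.
\end{condition}

\begin{condition}\label{condLink}
If $\sigma$ and $\tau$ are unit squares at distance greater than $M$,
then $\lk(\iota\sigma,\iota\tau)=0$.
\end{condition}

\begin{definition}
An {\em $M$-lattice} is a marked packing together with a map $\iota$
satisfying Conditions~\ref{condWalk} and~\ref{condLink}. We denote by
$f(v)$ the mark of the ball $\iota(v)$.
\end{definition}

A M\"obius image of an $M$-lattice is an $M$-lattice. We will see in
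Lemma~\ref{lZ3} that every marked $\Z^3$-packing is a $1$-lattice.
Unless stated otherwise, constants depend only on $M$.

For an edge $e=uv$ of $\Z^3$, let $\ell(e)$ be the sum of the
diameters of the balls visited by its walk. The realization of this
walk stays within chordal distance $\ell(e)$ of $f(u)$.
Condition~\ref{condWalk} and~\eqref{eqVolume} give
\begin{equation}\label{eqEnergy}
 \sum_e\ell(e)^3\le C.
\end{equation}

\subsection{The model problem}\label{subsectModelDef}

Every function $\varphi$ on $\Z^3$ is extended to $\R^3$ by
$\varphi(x)=\varphi(\lfloor x\rfloor)$, where the integer part is
taken in each coordinate. A {\em rescaling} of an $M$-lattice is a map
$$
 f_{a,\rho}(x)=f(a+\rho x),\qquad a\in\R^3,\quad\rho\ge1.
$$
The number $\rho$ is its {\em scale}. Convergence {\em in measure} of
maps $\R^3\to S^3$ will mean convergence in measure on each bounded
set, with respect to the metric $d$. This convergence is metrizable.

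\begin{definition}
A {\em model map} is a limit in measure of rescalings of $M$-lattices
whose scales tend to infinity. The lattices may vary along the
sequence. The set of model maps is denoted by $\cG$.
\end{definition}

By a diagonal argument, $\cG$ is closed under convergence in measure.
If $g\in\cG$, then $T\circ g(x_0+t\,\cdot)\in\cG$ for all M\"obius
transformations $T$, all $x_0\in\R^3$, and all $t>0$. The model
problem is to describe $\cG$.

A homeomorphism $g$ of $S^3$ is called {\em $K$-quasiconformal} if it
belongs to $W^{1,3}$ and $|Dg|^3\le K|J_g|$ almost everywhere, where
$J_g$ is the Jacobian. Both orientations are allowed. We will use the
following known results. In the first three, $g$ belongs to
$W^{1,3}_{\rm loc}(\R^3,S^3)$ and satisfies $|Dg|^3\le KJ_g$ almost
everywhere.
\begin{enumerate}
\item[(Q1)] The map $g$ has a continuous representative~\cite{GHP}.
\item[(Q2)] If this representative is not constant, then it is open,
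it takes null sets to null sets, and $J_g>0$ almost everywhere
(Reshetnyak's theory; see~\cite[Chs.~I, II]{Rickman}).
\item[(Q3)] If it is injective, then it extends to a
$K$-quasiconformal homeomorphism of $S^3$ \cite[\S~17]{Vaisala}.
\item[(Q4)] Every sequence of $K$-quasiconformal homeomorphisms of
$S^3$ has a subsequence that either converges uniformly to a
homeomorphism or converges to a constant locally uniformly outside one
point \cite[\S\S~19--21]{Vaisala},~\cite{GM}.
\end{enumerate}

\section{Linking Numbers of Cycles of Balls}\label{sectLink}

\subsection{The case where the cycles have three or four balls}

We equip $\R\times\R^4$ with the Lorentz form
$\lp xy=-x^0y^0+x'\cdot y'$, where $x=(x^0,x')$. Call $X$ a {\em
future vector} if $X^0>0$ and $\lp XX\le0$. Two future vectors satisfy
\begin{equation}\label{eqCS}
 \lp XY\le-\sqrt{\lp XX\lp YY},
\end{equation}
and $\lp XY=0$ only if they are proportional null vectors. If
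$\lp XX<0$, then the form is positive definite on $X^\perp$.

For $z\in\R^4$ with $|z|\le1$, put $\hat z=(1,z)$. A ball with center
$\nu\in S^3$ and angular radius $\theta$ is represented by the vector
$x=(\cos\theta,\nu)/\sin\theta$. Then $\lp xx=1$, and the ball is
$\{z\in S^3:\lp x{\hat z}\ge0\}$.

Let $x$, $y$ represent two distinct balls of a packing, with radii
$\theta$, $\theta'$ and angle $\phi$ between their centers. Then
$\theta+\theta'\le\phi\le\pi$ and $\theta+\theta'<\pi$. Hence
\begin{equation}\label{eqProduct}
 \lp xy=\frac{\cos\phi-\cos\theta\cos\theta'}{\sin\theta\sin\theta'}\le-1,
\end{equation}
with equality exactly when the balls touch. Since
$\cot\theta+\cot\theta'>0$, the sum $x+y$ is a future vector. If the
balls touch at $t$, then $\lp{x+y}{\hat t}=0$, so $x+y$ is a positive
multiple of $\hat t$.

For two cycles of length four, the assertion about tangencies in the
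next lemma is due to Maehara and Oshiro~\cite{MO}.

\begin{lemma}\label{lShort}
Let $c$ and $c'$ be simple cycles of $\Gamma$ with no common vertex.
Let their balls be represented, in cyclic order, by $x_1,\dots,x_m$
and $y_1,\dots,y_n$, where $m,n\in\{3,4\}$. Suppose that
$\lk(c,c')\ne0$. Then $m=n=4$, every ball of $c$ touches every ball of
$c'$, and
\begin{equation}\label{eqX}
 x_1+x_3=x_2+x_4=y_1+y_3=y_2+y_4=X,\qquad\lp XX=-4.
\end{equation}
\end{lemma}
\begin{proof}
1. Let $P\subset\R^4$ be the convex hull of the $m$ points at which
consecutive balls of $c$ touch. Let $L_i$ be the set
$\{z:|z|\le1,\ \lp{x_i}{\hat z}\ge0\}$ with the points of contact with
the balls of $c'$ removed. It is convex, because only extreme points
have been removed. Define $P'$ and $L_j'$ in the same way for $c'$.

The arc of $c$ inside the $i$th ball can be deformed in $L_i$ to a
chord, and the resulting polygon lies in $P$. Thus $c$ bounds a
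$2$-chain in $P\cup\bigcup L_i$. Likewise, $c'$ bounds a $2$-chain in
$P'\cup\bigcup L_j'$. Since $\lk(c,c')\ne0$, these two sets meet.

If $z\in L_i\cap L_j'$, then $\lp{x_i+y_j}{\hat z}\ge0$. So $x_i+y_j$
and $\hat z$ are proportional null vectors, and $z$ is a point of
contact. Such points have been removed, whence
$L_i\cap L_j'=\varnothing$. If $z\in P$, then $\hat z$ is a nonzero
combination of the vectors $x_i+x_{i+1}$ with nonnegative
coefficients, and $\lp{y_j}{\hat z}<0$ by~\eqref{eqProduct}. Hence
$P\cap L_j'=\varnothing$, and similarly $P'\cap L_i=\varnothing$. It
follows that there is a point $z\in P\cap P'$.

\smallskip

2. Write
$$
 \hat z=\sum_ia_ix_i=\sum_jb_jy_j,\qquad
 a=\sum_ia_i>0,\quad b=\sum_jb_j>0,
$$
where the coefficients $a_i,b_j\ge0$ come from combinations of the
vectors $x_i+x_{i+1}$ and $y_j+y_{j+1}$. By~\eqref{eqProduct},
\begin{equation}\label{eqTest}
 \lp{x_i}{\hat z}\le-b\quad\text{for all } i.
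\end{equation}
If $m=3$, then $\lp{x_1+x_2+x_3}{\hat z}=-a$, and therefore $a\ge3b$.

Let $m=4$. Then $a_1+a_3=a_2+a_4=a/2$. Put $X=x_1+x_3$, $Y=x_2+x_4$,
$\alpha=-\lp XX\ge0$, and $\beta=-\lp YY\ge0$. Since $\lp XY=-4$,
inequality~\eqref{eqCS} gives $\alpha\beta\le16$. We have
$\lp X{x_1}=\lp X{x_3}=-\alpha/2$ and $\lp X{x_2}=\lp X{x_4}=-2$, and
similar formulas hold for $Y$. So~\eqref{eqTest} yields
\begin{equation}\label{eqAB}
 -\lp X{\hat z}=a(1+\alpha/4)\ge2b,\qquad
 -\lp Y{\hat z}=a(1+\beta/4)\ge2b.
\end{equation}
As $\min(\alpha,\beta)\le4$, we get $a\ge b$.

\smallskip

3. Exchanging the two cycles, we see that $a=b$ and $m=n=4$.
Now~\eqref{eqAB} gives $\alpha,\beta\ge4$, so $\alpha=\beta=4$. The
vector $X-Y$ is then null and orthogonal to $X$, whence $X=Y$.
Moreover, equality holds in~\eqref{eqAB}, and therefore
in~\eqref{eqTest}. Thus
$$
 0=\lp{x_1-x_3}{\hat z}=(a_1-a_3)\bigl(1-\lp{x_1}{x_3}\bigr),
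$$
so $a_1=a_3$. Similarly $a_2=a_4$, and hence $\hat z=aX/2$. The same
argument applies to $c'$, which proves~\eqref{eqX}. Finally,
$\sum_{i,j}\lp{x_i}{y_j}=4\lp XX=-16$. By~\eqref{eqProduct}, each of
the sixteen terms equals $-1$.
\end{proof}

\begin{lemma}\label{lZ3}
In a $\Z^3$-packing, two unit squares with no common vertex have
linking number zero. In particular, a marked $\Z^3$-packing with
$\iota(v)=B_v$ is a $1$-lattice.
\end{lemma}
\begin{proof}
Suppose that $\lk(\sigma,\tau)\ne0$. The square $\tau$ cannot have
vertices strictly on both sides of the plane of $\sigma$. So one of
the two unit cubes with face $\sigma$ has no vertex in common with
$\tau$. The suitably oriented faces of this cube add up to zero, and
therefore a second face is linked with $\tau$. By Lemma~\ref{lShort},
at least six balls touch all four balls of $\tau$.

Let $y_1,\dots,y_4$ represent the balls of $\tau$, and let $X$ be as
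in~\eqref{eqX}. The vectors $X$, $y_1-y_3$, $y_2-y_4$ are mutually
orthogonal and not null. Hence the orthogonal complement of the $y_j$
is a Euclidean plane. If $x$ represents one of the six balls, then
$x-X/2$ lies in this plane, because $\lp x{y_j}=-1$ and
$\lp X{y_j}=-2$. For two such vectors we have
$$
 \lp{x-X/2}{\tilde x-X/2}=\lp x{\tilde x}+1.
$$
This equals $2$ if $x=\tilde x$ and is nonpositive otherwise. But a
Euclidean plane contains at most four nonzero vectors with pairwise
nonpositive products.
\end{proof}

\subsection{The case of long cycles}

Fix an $M$-lattice.

\begin{lemma}\label{lBox}
Let $\Pi$ be a product of three segments with integer ends, some of
which may be points. Let $c$ be a cycle of $\Z^3$ contained in $\Pi$,
and let $c'$ be a cycle at distance greater than $M$ from $\Pi$. Then
$\lk(\iota c,\iota c')=0$.
\end{lemma}
\begin{proof}
The cycle $c$ is a sum of unit squares contained in $\Pi$. The set of
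points at distance at least $M+1$ from $\Pi$ is a simply connected
union of unit cubes, and it contains $c'$. So $c'$ is a sum of unit
squares contained in this set. Now apply Condition~\ref{condLink} to
each pair of squares.
\end{proof}

A {\em rectangle} will mean the boundary curve of a nondegenerate
plane rectangle with sides parallel to the axes. Rectangles in
parallel planes are oriented alike. A {\em Hopf pair} is a pair of
rectangles
$$
 \gamma=\partial\bigl([a_1,a_3]\times[b_1,b_3]\times\{c_2\}\bigr),\qquad
 \gamma'=\partial\bigl([a_2,a_4]\times\{b_2\}\times[c_1,c_3]\bigr),
$$
where $a_1<a_2<a_3<a_4$, $b_1<b_2<b_3$, and $c_1<c_2<c_3$. We fix the
orientations so that $\lk(\gamma,\gamma')=1$. The pair is {\em
admissible} if the ten parameters are integers and consecutive terms
in each of the three chains differ by at least $M+2$. The two curves
are then at distance at least $M+2$.

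\begin{lemma}\label{lKappa}
The number $\kappa=\lk(\iota\gamma,\iota\gamma')$ is the same for all
admissible Hopf pairs.
\end{lemma}
\begin{proof}
Any two admissible pairs are joined by a sequence of admissible pairs
in which each step changes one parameter by one. Indeed, both can be
moved to the termwise maximum of their parameters, by raising the
terms of each chain in turn, starting from the last.

Such a step leaves one rectangle fixed and changes the other by a sum
of unit squares. Each of these squares lies within distance one of the
moving rectangle, hence at distance at least $M+1$ from the fixed one.
By Lemma~\ref{lBox}, the linking number does not change.
\end{proof}

\section{Solution of the Model Problem}\label{sectModel}

\subsection{Estimates in the critical Sobolev space}

For $\varphi:\Z^3\to\R^k$ and $\Omega\subset\R^3$, let
$E(\varphi,\Omega)$ be the sum of $|\varphi(u)-\varphi(v)|^3$ over the
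edges $uv$ of the closed unit cubes that meet $\Omega$. Let
$\tilde\varphi$ be the continuous extension of $\varphi$ that is
trilinear on each unit cube. Adding up the estimates on single cubes,
we get
\begin{equation}\label{eqInterp}
 \int_\Omega|D\tilde\varphi|^3\,dx+\int_\Omega|\tilde\varphi-\varphi|^3\,dx
 \le CE(\varphi,\Omega).
\end{equation}

The next lemma controls the differences between the values of a
function at comparable scales. It plays the role of observation~(I) in
the Introduction.

\begin{lemma}\label{lDiff}
Let $\rho\ge1$, and let $\Omega$ be either the cube $Q(a,\rho)$ or a
shell $Q(a,\lambda\rho)\setminus Q(a,\rho)$ with
$2\le\lambda\le\lambda_0$. Then there is $\mu\in\R^k$ such that
$$
 \frac1{|\Omega|}\int_\Omega|\varphi-\mu|^3\,dx\le
 C(\lambda_0)E(\varphi,\Omega).
$$
\end{lemma}
\begin{proof}
Apply the Poincar\'e inequality to $\tilde\varphi$ and
use~\eqref{eqInterp}. The constant does not depend on $\rho$ because
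the exponent equals the dimension.
\end{proof}

\begin{lemma}\label{lCompact}
Every sequence of rescalings with scales tending to infinity has a
subsequence converging in measure. Every $g\in\cG$ belongs to
$W^{1,3}_{\rm loc}(\R^3,S^3)$ and, as a map into $\R^4$, satisfies
\begin{equation}\label{eqModelEnergy}
 \int_{\R^3}|Dg|^3\,dx\le C.
\end{equation}
The set $\cG$ is compact for convergence in measure.
\end{lemma}
\begin{proof}
Regard $f$ as a map into $\R^4$ and put $F(x)=\tilde f(a+\rho x)$.
By~\eqref{eqEnergy} and~\eqref{eqInterp},
$$
 |F|\le1,\qquad\int_{\R^3}|DF|^3\,dx\le C,\qquad
 \int_{\R^3}|F-f_{a,\rho}|^3\,dx\le C\rho^{-3}.
$$
The assertions follow from the Rellich theorem, the weak lower
semicontinuity of the energy, and the fact that $\cG$ is closed.
\end{proof}

Convergence in measure does not control any single curve. It does
control most translates of a curve, and this is enough for linking
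numbers.

\begin{lemma}\label{lCurves}
Let $f^j$ and $\iota_j$ correspond to a sequence of $M$-lattices.
Suppose that $\rho_j\to\infty$ and that $f^j_{a_j,\rho_j}$ converges
in measure to a continuous map $g$. Let $\gamma$ be a rectangle and
let $\varepsilon>0$. Then, for all large $j$, there is a rectangle
$\gamma_j$ with integer vertices such that, for suitable
parametrizations, $(\gamma_j-a_j)/\rho_j$ is uniformly
$\varepsilon$-close to $\gamma$ and the realization of
$\iota_j\gamma_j$ is uniformly $\varepsilon$-close to $g\circ\gamma$.
\end{lemma}
\begin{proof}
In this proof the constants may depend on $\gamma$. Fix
$\delta\in(0,1)$. Round the vertices of $a_j+\rho_j\gamma$ to integer
points, and consider the translates of the resulting rectangle by the
vectors $w\in\Z^3$ with $\|w\|\le\delta\rho_j$. There are at least
$(\delta\rho_j)^3$ translates. Each vertex or edge of $\Z^3$ lies on
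at most $C\rho_j$ of them.

Call a vertex $v$ bad if
$d\bigl(f^j(v),g((v-a_j)/\rho_j)\bigr)>\delta$. Since $g$ is
continuous, convergence in measure shows that the union of the
translates contains $o(\rho_j^3)$ bad vertices. Averaging over $w$ and
using~\eqref{eqEnergy} and Markov's inequality, we find a translate
$\gamma_j$ which has $o(\rho_j)$ bad vertices and satisfies
$$
 \sum_{e\subset\gamma_j}\ell(e)^3\le C\delta^{-3}\rho_j^{-2}.
$$
By H\"older's inequality, the sum of $\ell(e)$ over any
$\lfloor\delta^3\rho_j\rfloor$ consecutive edges of $\gamma_j$ is at
most $C\delta$. For large $j$, every such arc contains a vertex that
is not bad. So, if $e\subset\gamma_j$ is an edge with an end $u$, the
realization of its walk lies within $C\delta+\omega(\delta^3)$ of
$g((u-a_j)/\rho_j)$. Here $\omega$ is the modulus of continuity of $g$
on a fixed compact neighborhood of $\gamma$. It remains to take
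$\delta$ small.
\end{proof}

\subsection{Description of the model maps}

\begin{theorem}\label{thModel}
There is $K=K(M)$ such that every $g\in\cG$ coincides almost
everywhere either with a constant or with a $K$-quasiconformal
homeomorphism of $S^3$.
\end{theorem}
\begin{proof}
1. Suppose first that a nonzero linear map $A:\R^3\to\R^3\subset S^3$
belongs to $\cG$. Then~\eqref{eqModelEnergy} reads
$$
 \int_{\R^3}\left(\frac{2|A|}{1+|Ax|^2}\right)^3dx\le C.
$$
The integral is infinite if $A$ is singular, and it equals
$2\pi^2|A|^3/|\det A|$ otherwise. So $A$ is invertible and
\begin{equation}\label{eqLinear}
 |A|^3\le K|\det A|.
\end{equation}

\smallskip

2. Now let $g\in\cG$ be arbitrary. If $g(x)\ne\infty$ and $t>0$,
denote by $T_{x,t}$ the M\"obius transformation $z\mapsto(z-g(x))/t$.
Call $x$ {\em regular} if $g(x)\ne\infty$ and the maps
$T_{x,t}\circ g(x+t\,\cdot)$ converge in measure, as $t\to0$, to a
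nonzero linear map $A_x$. In that case $A_x\in\cG$, so $A_x$
satisfies~\eqref{eqLinear}.

A Sobolev map is approximately differentiable almost everywhere, and
its approximate and weak derivatives agree~\cite[Sec.~6.1]{EG}. Also,
$Dg=0$ almost everywhere on the set where $g=\infty$. Hence almost
every $x$ with $Dg(x)\ne0$ is regular, and $A_x$ is $Dg(x)$ written in
the stereographic chart. This chart is conformal, so
\begin{equation}\label{eqDistortion}
 |Dg|^3\le K|J_g|\quad\text{almost everywhere.}
\end{equation}

\smallskip

3. Let $x\ne x'$ be regular points. We claim that
\begin{equation}\label{eqTwoPoints}
 \sgn\det A_x=\sgn\det A_{x'},\qquad g(x)\ne g(x').
\end{equation}
Write $g=\lim f^j_{a_j,\rho_j}$. If $t_j\to0$ slowly enough, then
$t_j\rho_j\to\infty$ and
\begin{equation}\label{eqBlowUp}
 T_{y,t_j}\circ f^j_{a_j+\rho_jy,\,t_j\rho_j}\to A_y
 \quad\text{in measure for } y=x \text{ and } y=x'.
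\end{equation}
The maps on the left are rescalings of M\"obius images of the $j$th
lattice. These images have the same linking numbers as the lattice
itself.

Fix a Hopf pair $\gamma,\gamma'$. Apply Lemma~\ref{lCurves}, with a
small $\varepsilon$, to both rectangles and to the
sequence~\eqref{eqBlowUp}. For large $j$ we obtain an admissible Hopf
pair whose realization has linking number
$\lk(A_y\gamma,A_y\gamma')=\sgn\det A_y$. By Lemma~\ref{lKappa}, this
number is the constant $\kappa$ of the $j$th lattice, both for $y=x$
and for $y=x'$. This proves the first relation
in~\eqref{eqTwoPoints}.

Suppose that $g(x)=g(x')$, so that $T_{x,t_j}=T_{x',t_j}$. Take any
rectangle $\gamma$. The curve $A_x\gamma$ bounds a flat parallelogram.
Since $A_{x'}$ is invertible, there is a rectangle $\gamma''$ such
that one side of $A_{x'}\gamma''$ crosses the parallelogram
transversally at its center. We take $\gamma''$ so large that the
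other three sides miss the parallelogram. Then
$\lk(A_x\gamma,A_{x'}\gamma'')=\pm1$.

Apply Lemma~\ref{lCurves} to $\gamma$ with $y=x$ and to $\gamma''$
with $y=x'$. For large $j$ we obtain rectangles $\gamma_j$,
$\gamma_j''$ with $\lk(\iota_j\gamma_j,\iota_j\gamma_j'')=\pm1$. They
lie within $O(t_j\rho_j)$ of the points $a_j+\rho_jx$ and
$a_j+\rho_jx'$, respectively. Since $t_j\to0$, this contradicts
Lemma~\ref{lBox}. Thus~\eqref{eqTwoPoints} is proved.

\smallskip

4. By~\eqref{eqDistortion} and~\eqref{eqTwoPoints}, we have
$|Dg|^3\le KJ_g$ almost everywhere, possibly after a reflection in the
domain. By~(Q1), we may take $g$ continuous. Suppose that it is not
constant. By~(Q2), the map $g$ is open and almost every point is
regular, and the image of the remaining points is a null set.

If $g$ were not injective, the images of two disjoint open sets would
have a nonempty open intersection. Almost every point of this
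intersection would have two regular preimages, contrary
to~\eqref{eqTwoPoints}. So $g$ is injective, and (Q3) completes the
proof.
\end{proof}

\begin{remark}\label{remProper}
By Theorem~\ref{thModel}, a model map of the form
\begin{equation}\label{eqJordan}
 b\ln|x|+\psi(x/|x|),\qquad b\in\R^3,\quad\psi\ \text{bounded},
\end{equation}
is constant. In the language of~\cite{Gur}, the exponent zero behaves
like a proper eigenvalue: its eigenvectors are the constants, and they
have no associated vectors.
\end{remark}

\section{Uniqueness of the Accumulation Point}\label{sectMain}

\subsection{Formulation of the main results}

\begin{theorem}\label{thMain}
Every $\Z^3$-packing has exactly one accumulation point in $S^3$.
\end{theorem}

For other graphs, we impose the following condition.

\begin{condition}\label{condGraph}
The graph $\Gamma$ is connected, locally finite, and quasi-isometric
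to $\Z^3$. For each $l$ there is $R$ such that every closed walk of
length at most $l$, regarded as an integer cycle, is a sum of cycles
of length three or four lying in the $R$-neighborhood of the walk.
\end{condition}

This condition holds for the edge graph of any triply periodic
face-to-face tiling of $\R^3$ by polytopes whose two-dimensional faces
are triangles and quadrilaterals. Indeed, the faces generate all
cycles, and there are finitely many closed walks of a given length up
to periods. Examples are the contact graphs of the face-centered cubic
and hexagonal close packings.

\begin{theorem}\label{thGraphs}
A packing whose contact graph satisfies Condition~\ref{condGraph} has
exactly one accumulation point in $S^3$.
\end{theorem}

\subsection{Comparison of three consecutive scales}

Consider an $M$-lattice none of whose marks is $\infty$. Among the
closed Euclidean balls $D\subset\R^3$ (points included) such that
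$$
 |\{x\in Q(a,\rho):f(x)\in D\}|\ge\tfrac34|Q(a,\rho)|,
$$
choose one of least radius. It exists because $f$ takes finitely many
values on the cube. Denote this ball by $D(a,\rho)$, its center by
$p(a,\rho)$, and its radius by $s(a,\rho)$.

Thus $s(a,\rho)$ is an oscillation of $f$ that ignores additive
constants and is insensitive to a few very large balls. By
Condition~\ref{condWalk}, each value of $f$ is taken at a bounded
number of vertices. So $s(a,\rho)>0$ once $\rho$ exceeds a constant.
We then define the {\em normalized rescaling}
$$
 \hat f_{a,\rho}=\frac{f_{a,\rho}-p(a,\rho)}{s(a,\rho)},
$$
which is a rescaling of another $M$-lattice.

The next lemma plays the role of observation~(II) in the Introduction.

\begin{lemma}\label{lThree}
There are $L\ge4$, $C_0$, and $\rho_*\ge1$, depending only on $M$,
with the following property. For all $a\in\R^3$ and $\rho\ge\rho_*$,
we have $s(a,\rho)>0$, and the inequalities
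\begin{equation}\label{eqThree}
 s(a,\rho')\le\tfrac12s(a,\rho),\qquad
 |p(a,\rho')-p(a,\rho)|\le C_0s(a,\rho)
\end{equation}
hold for at least one of the values $\rho'=\rho/L$ and $\rho'=L\rho$.
\end{lemma}
\begin{proof}
1. Every normalized rescaling $h$ satisfies
\begin{equation}\label{eqNormal}
\begin{aligned}
 |\{x\in Q:|h(x)|\le1\}|&\ge\tfrac34|Q|,\\
 |\{x\in Q:|h(x)-z|<\tfrac12\}|&\le\tfrac34|Q|\quad(z\in\R^3).
\end{aligned}
\end{equation}
The first condition involves a closed subset of $S^3$ and the second
an open one, so both pass to limits in measure. No constant map
satisfies both.

Let $\cG^*$ be the set of model maps satisfying~\eqref{eqNormal}. By
Theorem~\ref{thModel}, it consists of $K$-quasiconformal
homeomorphisms of $S^3$. By Lemma~\ref{lCompact}, it is compact for
convergence in measure. Since it contains no constants, (Q4) shows
that it is compact for uniform convergence as well.

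\smallskip

2. Each $g\in\cG^*$ is injective, so at most one of the points $g(0)$,
$g(\infty)$ is $\infty$. By compactness, there is $N$ such that
$$
 \min\bigl(|g(0)|,|g(\infty)|\bigr)\le N\quad\text{for all } g\in\cG^*.
$$
By equicontinuity, there is $L\ge4$ such that every $g\in\cG^*$ has at
least one of the following properties:
\begin{enumerate}
\item[(a)] $|g(0)|\le N$, and $|g-g(0)|\le1/4$ on $Q(0,1/L)$;
\item[(b)] $|g(\infty)|\le N$, and $|g-g(\infty)|\le1/4$ outside
$Q(0,L/2)$.
\end{enumerate}
Put $C_0=N+1$.

\smallskip

3. Suppose that no $\rho_*$ works with these $L$ and $C_0$. Then there
are counterexamples with $\rho_j\to\infty$. By Lemma~\ref{lCompact},
we may assume that their normalized rescalings $h_j$ converge in
measure to some $g\in\cG^*$.

In case~(a), for large $j$, the closed ball of radius $1/2$ about
$g(0)$ contains the values of $h_j$ on more than three quarters of
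$Q(0,1/L)$. So, after normalization, $D(a_j,\rho_j/L)$ has radius at
most $1/2$ and meets this ball. This gives~\eqref{eqThree} with
$\rho'=\rho_j/L$. In case~(b), the same argument
gives~\eqref{eqThree} with $\rho'=L\rho_j$, because $Q(0,L/2)$ fills
only one eighth of $Q(0,L)$. Both cases contradict the choice of the
sequence.
\end{proof}

For fixed $a$, call a scale $\rho\ge\rho_*$ {\em inward}
if~\eqref{eqThree} holds with $\rho'=\rho/L$, and {\em outward} if it
holds with $\rho'=L\rho$. If $\rho$ is outward, then
$s(a,\rho)\ge2s(a,L\rho)>0$, so $L\rho$ cannot be inward. Therefore
\begin{equation}\label{eqPersist}
 \text{if $\rho$ is outward, then so are $L\rho$, $L^2\rho,\dots$}
\end{equation}
In this case the radii $s(a,L^k\rho)$ decay geometrically, and the
centers $p(a,L^k\rho)$ converge in $\R^3$.

\subsection{Proof of the main results}

\begin{lemma}\label{lLimit}
For every $M$-lattice, $f(v)$ has a limit in $S^3$ as
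$\|v\|\to\infty$.
\end{lemma}
\begin{proof}
1. After a M\"obius transformation, $\infty$ is an interior point of
one of the balls and differs from its mark. All the marks then lie in
a bounded subset of $\R^3$, where the Euclidean and chordal metrics
are comparable. We regard $f$ as a map into $\R^3$.
By~\eqref{eqEnergy}, we have $E(f,\R^3)<\infty$.

Put $R_k=L^k\rho_*$ and take $a=0$. If all the scales $R_k$ were
inward, we would have $s(0,R_k)\ge2^ks(0,R_0)\to\infty$. This is
impossible because $f$ is bounded. So one of these scales is outward.
By~\eqref{eqPersist}, there is $\xi\in\R^3$ such that
\begin{equation}\label{eqXi}
 p(0,R_k)\to\xi,\qquad s(0,R_k)\to0.
\end{equation}

\smallskip

2. Relation~\eqref{eqXi} concerns only a majority of the vertices. To
reach every vertex, let $\|v\|\ge2\rho_*$, and put
$$
 \varepsilon=\varepsilon(v)=E\bigl(f,\{x:\|x\|\ge\|v\|/2\}\bigr)^{1/3}.
$$
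Then $\varepsilon(v)\to0$ as $\|v\|\to\infty$. Let $n$ be the largest
integer with $R_n\le\|v\|/2$. Write $s_k=s(v,R_k)$ and $p_k=p(v,R_k)$.

Apply Lemma~\ref{lDiff} to the cube $Q(v,R_k)$, where $k\le n$.
Chebyshev's inequality gives $s_k\le C\varepsilon$. It also shows that
any set containing the values of $f$ on a fixed proportion of this
cube is within distance $C\varepsilon$ of the point $\mu$. This
applies to $D(v,R_k)$, to $D(v,R_{k-1})$ if $k\ge1$, and to the single
point $f(v)$ if $k=0$. Hence
\begin{equation}\label{eqOneStep}
 \max_{0\le k\le n}s_k+\max_{1\le k\le n}|p_k-p_{k-1}|+|f(v)-p_0|
 \le C\varepsilon.
\end{equation}

\smallskip

3. Take $a=v$. Let $k_0$ be the least $k\in\{0,\dots,n\}$ for which
$R_k$ is outward, and put $k_0=n+1$ if there is none. By
Lemma~\ref{lThree} and~\eqref{eqPersist},
\begin{alignat*}{3}
 s_{k-1}&\le s_k/2,&\quad|p_{k-1}-p_k|&\le C_0s_k&\quad&(1\le k<k_0),\\
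 s_{k+1}&\le s_k/2,&\quad|p_{k+1}-p_k|&\le C_0s_k&\quad&(k_0\le k<n).
\end{alignat*}
So all the increments $|p_k-p_{k-1}|$, $1\le k\le n$, except possibly
the one with $k=k_0$, add up to at most $4C_0\max s_k$. Together
with~\eqref{eqOneStep}, this gives
\begin{equation}\label{eqChain}
 |f(v)-p_n|\le C\varepsilon,
\end{equation}
where $C$ does not depend on $n$.

\smallskip

4. Consider the shell $\Omega=Q(0,R_{n+2})\setminus Q(0,\|v\|/2)$. The
ratio of its radii lies between $L$ and $L^2$. Since $L\ge4$, it
contains $Q(v,R_n)$ up to a null set. Each of the balls $D(v,R_n)$ and
$D(0,R_{n+2})$ contains the values of $f$ on a fixed proportion of
$\Omega$. By Lemma~\ref{lDiff}, the distance between these balls is at
most $C\varepsilon$. Using~\eqref{eqOneStep} and~\eqref{eqChain}, we
obtain
$$
 |f(v)-p(0,R_{n+2})|\le C\varepsilon(v)+s(0,R_{n+2}).
$$
Now~\eqref{eqXi} shows that $f(v)\to\xi$.
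\end{proof}

\begin{proof}[Proof of Theorem~\ref{thMain}]
By Lemmas~\ref{lZ3} and~\ref{lLimit}, the marks of the balls $B_v$
converge to one point. By~\eqref{eqVolume}, the diameters of the balls
tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thGraphs}]
Mark the packing. Let $\iota:\Z^3\to\Gamma$ be a quasi-isometry, and
assign a shortest walk to each edge. Condition~\ref{condWalk} holds
for large $M$.

By Condition~\ref{condGraph}, the image $\iota\sigma$ of a unit square
is a sum of cycles of length three or four lying at bounded distance
from it. If two unit squares are far enough apart, then no vertex of
the cycles for one is equal or adjacent to a vertex of the cycles for
the other. By Lemma~\ref{lShort}, such cycles have linking number
zero. So Condition~\ref{condLink} also holds for large $M$, and
Lemma~\ref{lLimit} gives a limit $\xi$ of $f(v)$.

Every ball $B$ is joined to some $\iota(v)$ by a walk of bounded
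length. As $B$ runs through distinct balls, local finiteness shows
that these walks leave every finite subset of $\Gamma$. Hence
$\|v\|\to\infty$, and the sum of the diameters along the walk tends to
zero by~\eqref{eqVolume}. So the balls converge to $\xi$.
\end{proof}

\section{Behavior of Packings near the Accumulation Point}\label{sectQS}

\subsection{Formulation of the result}

\begin{theorem}\label{thQS}
The accumulation point of a $\Z^3$-packing lies on none of its balls.
Suppose that this point is $\infty$, and let $z_v$ and $r_v$ be the
Euclidean center and radius of $B_v$. Then the following assertions
hold with absolute constants $C$ and $\alpha\in(0,1]$.
\begin{enumerate}
\item[$1.$] If $|u-v|=1$, then $r_u\le Cr_v$.
\item[$2.$] If $u\ne v$, $w\ne v$, and $t=|u-v|/|w-v|$, then
$$
 |z_u-z_v|\le C\max(t^\alpha,t^{1/\alpha})\,|z_w-z_v|.
$$
\item[$3.$] The balls with centers $z_v$ and radii $Cr_v$ cover
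$\R^3$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thQS}}

In this subsection $M=1$, and we consider marked $\Z^3$-packings with
accumulation point $\infty$. This point is not interior to any ball.
So the marks are finite, $|f(v)|\to\infty$, and each $B_v$ is a
Euclidean ball or a half-space.

\begin{lemma}\label{lDoubling}
There are an absolute integer $\rho^*\ge\max(\rho_*,2)$ and an
absolute constant $C_1\ge2$ such that, for $\rho\ge\rho^*$ and
$\|a'-a\|\le\rho$,
\begin{gather}
 s(a,\rho)\le\tfrac12s(a,L\rho),\qquad
 |p(a,\rho)-p(a,L\rho)|\le C_0s(a,L\rho),\label{eqGrowth}\\
 s(a,L\rho)+s(a',\rho)+|p(a',\rho)-p(a,\rho)|\le C_1s(a,\rho).
 \label{eqDoubling}
\end{gather}
Moreover, every open ball of radius $s(a,\rho)$ with center within
$(2C_0+2)s(a,\rho)$ of $p(a,\rho)$ contains at least two marks.
\end{lemma}
\begin{proof}
1. If some scale $\rho$ were outward, the balls $D(a,L^k\rho)$ would
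stay in a bounded set by~\eqref{eqPersist}. This set would contain
infinitely many marks, which is impossible. So every scale is inward,
and~\eqref{eqGrowth} holds for all $\rho\ge\rho_*$.

\smallskip

2. Let $g\in\cG^*$ be a limit of normalized rescalings
$h_j=\hat f^j_{a_j,\rho_j}$ of such packings, where $\rho_j\to\infty$.
Suppose that $g(\infty)$ is finite. Choose $k\ge1$ such that
$|g-g(\infty)|\le1/4$ outside $Q(0,L^k/2)$. As in the proof of
Lemma~\ref{lThree}, we get $s(a_j,L^k\rho_j)\le s(a_j,\rho_j)/2$ for
large $j$. This contradicts~\eqref{eqGrowth}. Hence
$g(\infty)=\infty$, and $g$ is a homeomorphism of $\R^3$.

\smallskip

3. Suppose that the lemma is false. Then there is a sequence as in
item~2 for which either~\eqref{eqDoubling} fails with $C_1=j$ for all
$j$, or the last assertion fails for all $j$.

The map $g$ is bounded on $Q(0,L)$. So a fixed ball contains the
values of $h_j$ on $Q(0,L)$ outside a set of measure $o(1)$. This
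bounds the normalized left-hand side of~\eqref{eqDoubling} and
excludes the first possibility.

In the second case, we may assume that the normalized centers of the
offending balls converge to a point $z$. The set where $|g-z|<1/2$ is
open and nonempty. So $h_j$ takes values in the normalized offending
ball on a set whose measure is bounded below. The number of marks in
this ball therefore tends to infinity, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thQS}]
1. Now put $R_k=L^k\rho^*$, $s_k(v)=s(v,R_k)$, and $p_k(v)=p(v,R_k)$.
By Lemma~\ref{lDoubling},
\begin{equation}\label{eqScales}
 2s_k(v)\le s_{k+1}(v)\le C_1s_k(v),\qquad
 |p_0(v)-p_k(v)|\le2C_0s_k(v).
\end{equation}
Let $B$ be a closed Euclidean ball or half-space whose interior
contains at most one mark, and let $r\in(0,\infty]$ be its radius. We
claim that, for every $v$,
\begin{equation}\label{eqRadius}
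 r\le C_1\max\bigl(s_0(v),\dist(p_0(v),B)\bigr),
\end{equation}
where the distance is Euclidean. Take the least $k\ge0$ with
$s_k(v)\ge\dist(p_0(v),B)$. By~\eqref{eqScales}, the right-hand side
of~\eqref{eqRadius} is at least $s_k(v)$. If $r>s_k(v)$, then $B$
contains a ball of radius $s_k(v)$ that contains the point of $B$
nearest to $p_0(v)$. The center of this smaller ball is within
$(2C_0+2)s_k(v)$ of $p_k(v)$, contrary to Lemma~\ref{lDoubling}. This
proves~\eqref{eqRadius}.

In particular, no $B_v$ is a half-space, so the accumulation point
lies on none of the balls. From now on we take the centers $z_v$ as
marks.

The ball $D(v,R_0)$ contains a center $z_u$ with $\|u-v\|\le\rho^*$.
Join $u$ to $v$ by a path of at most $3\rho^*$ edges and
apply~\eqref{eqRadius} successively to the balls along it. We find
that $B_v$ lies within $Cs_0(v)$ of $p_0(v)$. Together
with~\eqref{eqScales}, this gives
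\begin{equation}\label{eqUpper}
 r_v\le Cs_0(v),\qquad|z_v-p_k(v)|\le Cs_k(v)\quad(k\ge0).
\end{equation}

\smallskip

2. Let us prove the reverse bound
\begin{equation}\label{eqLower}
 s_0(v)\le Cr_v.
\end{equation}
First note that a ball of radius $t$ meets at most two balls of the
packing of radius greater than $7t$. Otherwise, shrinking three of
them, we would get three points at mutual distances at least $14t$ in
a ball of radius $8t$. This is impossible because $14>8\sqrt3$.

Let $V=Q(v,\rho^*)\cap\Z^3$, let $n$ be the number of points of $V$,
and put $t_i=(14n)^ir_v$. For some $i$ with $0\le i<n$, none of the
radii $r_u$, $u\in V$, lies in $(t_i,t_{i+1}]$. Let $W$ be the
component of $v$ in the subgraph of $\Z^3$ spanned by
$\{u\in V:r_u\le t_i\}$.

The balls indexed by $W$ lie within $2nt_i$ of $z_v$. Every vertex of
$V\setminus W$ adjacent to $W$ has radius greater than
$t_{i+1}=7\cdot2nt_i$, so there are at most two such vertices. The
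grid $V$ stays connected when any two vertices are removed. Hence $W$
contains all but at most two points of $V$. It follows that
$s_0(v)\le2nt_i$, which proves~\eqref{eqLower}.

Assertion~1 now follows from~\eqref{eqUpper}, \eqref{eqDoubling},
and~\eqref{eqLower}.

To prove assertion~3, let $z\in\R^3$ differ from all the centers, and
let $z_v$ be a center nearest to it. Apply~\eqref{eqRadius} to the
ball of radius $|z-z_v|$ about $z$. By~\eqref{eqUpper}
and~\eqref{eqLower}, we get $|z-z_v|\le Cr_v$.

\smallskip

3. For $u\ne v$, let $k=k(u,v)\ge0$ be the least integer with
$\|u-v\|\le R_k$. We claim that
\begin{equation}\label{eqTwoSided}
 C^{-1}s_k(v)\le|z_u-z_v|\le Cs_k(v).
\end{equation}
The upper bound follows from~\eqref{eqUpper} and~\eqref{eqDoubling}.

Suppose that $|z_u-z_v|/s_k(v)\to0$ along a sequence of packings and
pairs $u,v$. We have $|z_u-z_v|\ge r_v\ge C^{-1}C_1^{-k}s_k(v)$, so
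$k\to\infty$. Passing to a subsequence, we may assume that
$\hat f_{v,R_k}$ converges in measure to a homeomorphism $g$ of $\R^3$
and that $(u-v)/R_k\to y$. Here $\|y\|\ge1/L$.

Fix $m\ge1$. By~\eqref{eqUpper}, \eqref{eqScales},
and~\eqref{eqDoubling}, the whole ball $D(u,R_{k-m})$ lies within
$C2^{-m}s_k(v)$ of $z_u$. This ball contains the values of $f$ on
three quarters of $Q(u,R_{k-m})$. Convergence in measure therefore
gives
$$
 \limsup\left|\frac{z_u-p_k(v)}{s_k(v)}-g(y)\right|\le
 C2^{-m}+\max_{x\in Q(y,L^{-m})}|g(x)-g(y)|.
$$
Letting $m\to\infty$, we see that the left-hand side is zero. In the
same way, $(z_v-p_k(v))/s_k(v)\to g(0)$. Hence $g(y)=g(0)$, which is
impossible. This proves~\eqref{eqTwoSided}.

Finally, put $k=k(u,v)$ and $l=k(w,v)$. The number $t$ in assertion~2
is comparable with $L^{k-l}$. By~\eqref{eqTwoSided}
and~\eqref{eqScales}, the ratio $|z_u-z_v|/|z_w-z_v|$ is at most
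$C2^{k-l}$ if $k\le l$, and at most $CC_1^{k-l}$ if $k\ge l$. So
assertion~2 holds with $\alpha=\min(\log_L2,\,1/\log_LC_1)$.
\end{proof}

\section{Examples}\label{sectEx}

\subsection{Example 1: packings of the cubic lattice are not rigid}

Choose any angles $\phi_i$, $i\in\Z$, with $|\phi_i|<\pi/6$. Define
points $q_i\in\R^3$ by $q_0=0$ and
$q_{i+1}-q_i=(\cos\phi_i,\sin\phi_i,0)$. Consider the balls of radius
$1/2$ with centers
$$
 z_{(i,j,k)}=q_i+(0,j,k).
$$
The centers with a fixed first index form a unit square lattice. The
squared distance between $z_{(i,0,0)}$ and $z_{(i+1,j,k)}$ is
$1+2j\sin\phi_i+j^2+k^2$, which exceeds $1$ unless $j=k=0$. Centers
whose first indices differ by two or more are at distance at least
$\sqrt3$. So we have a packing whose contact graph is exactly $\Z^3$.

If all the $\phi_i$ equal one nonzero angle, the scaling limit is a
linear map that is not conformal. Thus one cannot take $K=1$ in
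Theorem~\ref{thModel}.

\subsection{Example 2: the case where neighbors are only close}

We construct disjoint balls $B_v$, $v\in\Z^3$, such that
\begin{equation}\label{eqNear}
 |z_u-z_v|\le C\min(r_u,r_v)\quad\text{whenever } |u-v|=1,
\end{equation}
and whose accumulation set is a circle.

For $x$ in the open positive octant, put $\sigma=x_1+x_2+x_3$ and
$$
 \Lambda(x)=(\ln\sigma,\ x_1/\sigma,\ x_2/\sigma).
$$
This map is injective, and the matrices $\sigma D\Lambda$ and their
inverses are bounded. For $t>t_0$ and $0<w_1,w_2<1$, put
$$
 \Psi(t,w_1,w_2)=\left(\Bigl(1+\frac{w_1}t\Bigr)\cos\ln t,\
 \Bigl(1+\frac{w_1}t\Bigr)\sin\ln t,\
 \frac1{\ln t}+\frac{w_2}t\right).
$$
If $t_0$ is large, then $tD\Psi$ is uniformly close to an orthogonal
matrix. The map $\Psi$ is then also injective, because a full turn
changes $1/\ln t$ by much more than $1/t$. So, for large $\sigma$, the
map $\Phi=\Psi\circ\Lambda$ is injective, and all singular values of
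$D\Phi$ are comparable with $\lambda(x)=1/(\sigma\ln\sigma)$.

Fix a large integer $N$. Fold $\Z$ onto $\{N,N+1,\dots\}$ by sending
$n\ge0$ to $N+2n$ and $n<0$ to $N-2n-1$. Applying this to each
coordinate, we get an injection $J$ of $\Z^3$ into the octant which
takes neighbors to points at distance at most $2$. The open balls of
radius $1/2$ about the points $J(v)$ have disjoint images under
$\Phi$. These images contain closed round balls $B_v$ with centers
$z_v=\Phi(J(v))$ and radii $r_v=c\lambda(J(v))$, where $c>0$ is a
small constant. They satisfy~\eqref{eqNear}. As $\sigma$ runs through
the large integers, $\ln\ln\sigma$ tends to infinity by steps tending
to zero. So the balls accumulate at every point of the unit circle in
the horizontal plane.

Note that the folded map $\Lambda(|x_1|,|x_2|,|x_3|)$ has the
logarithmic form~\eqref{eqJordan} and that its Jacobian changes sign.
This is what exact tangency rules out.

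\subsection{Example 3: a finite part of $\Z^4$ that cannot be packed}

Benjamini and Schramm observe that, by compactness, a sufficiently
large ball in $\Z^{d+1}$ cannot be packed in $\R^d$. They ask for an
estimate of its size \cite[Problem~3]{BS}. For $d=3$ and round balls,
Lemma~\ref{lShort} gives one.

We use the theorem of Conway and Gordon~\cite{CG} and
Sachs~\cite{Sachs}: every tame embedding of the complete graph $K_6$
in $S^3$ contains two disjoint cycles with odd linking number. The
same holds for any finite graph with a $K_6$ minor, since contracting
edges does not change linking numbers.

\begin{theorem}\label{thZ4}
The subgraph of $\Z^4$ spanned by the points with
$|v_1|+\dots+|v_4|\le4$ is not the contact graph of a packing in
$S^3$.
\end{theorem}
\begin{proof}
1. Let $H$ be the subgraph of $\Z^3$ spanned by the points with
$|v_1|+|v_2|+|v_3|\le3$. It has a $K_6$ minor. Indeed, take the sets
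$\{0\}$, $\{e_1\}$, and $S_n=\{n,n+e_1\}$ for $n=\pm e_2,\pm e_3$. The
first two are adjacent to each other and to every $S_n$. For
$n\perp n'$, the sets $S_n$ and $S_{n'}$ are joined through the vertex
$n+n'$. The sets $S_{\pm e_2}$ are joined through $e_2-e_1$, $-e_1$,
$-e_2-e_1$, and the sets $S_{\pm e_3}$ through $e_3+2e_1$, $2e_1$,
$-e_3+2e_1$.

Every closed walk in $H$ is a sum of unit squares of $H$. To see this,
take a vertex of the walk farthest from the origin in the graph
metric. If its two neighbors on the walk coincide, cancel the
backtrack. Otherwise the three vertices lie on a unit square whose
fourth vertex is closer to the origin, and we move the walk across
this square. Repeating these steps reduces the walk to a point.

\smallskip

2. Suppose that the graph in the theorem is a contact graph. It
contains $H\times\{-1,0,1\}$. Realize $H\times\{0\}$ by piecewise
smooth arcs that meet only at their ends. Then $H$ has disjoint cycles
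$c$, $c'$ such that $\lk(c\times\{0\},c'\times\{0\})$ is odd.

The cycle $c\times\{0\}$ is a sum of unit squares with vertices in
$(c\times\{0\})\cup(H\times\{1\})$. The cycle $c'\times\{0\}$ is a sum
of unit squares with vertices in
$(c'\times\{0\})\cup(H\times\{-1\})$. These two sets of vertices are
disjoint. The contact graph has no triangles, so by Lemma~\ref{lShort}
no square of the first family is linked with a square of the second.
Hence the linking number is zero, which is a contradiction.
\end{proof}

\end{document}
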